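\documentclass[12pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{claim}[thm]{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\p}{\partial}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\epsilon}
\newcommand{\bphi}{\bar\varphi}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\len}{len}
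\DeclareMathOperator{\tl}{tl}
\DeclareMathOperator{\pr}{pr}

\title[Hyperbolic groups that are commensurably coHopfian]{Hyperbolic groups without hanging Fuchsian subgroups are commensurably coHopfian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Stark and Woodhouse found one-ended hyperbolic groups that are not commensurably coHopfian, and conjectured that this behavior is governed by the maximal hanging Fuchsian vertex groups of the JSJ decomposition. We prove both parts of their conjecture. In particular, every one-ended hyperbolic group that does not split over a two-ended subgroup is commensurably coHopfian.
\end{abstract}

\maketitle

\section{Introduction}

The self-embeddings of a hyperbolic group are closely tied to its splittings. A group is \emph{coHopfian} if each of its injective endomorphisms is onto, and Sela~\cite{Sela} showed that torsion-free one-ended hyperbolic groups have this property. His argument iterates an embedding and controls the iterates by means of the JSJ decomposition. The problem changes character when the embedding is defined only on a finite-index subgroup, because the domains of the iterates shrink.

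A group $G$ is \emph{commensurably coHopfian} if every injective homomorphism from a finite-index subgroup of $G$ to $G$ has finite-index image. Poincar\'e duality groups are examples, by a theorem of Strebel~\cite{Strebel}. Answering a question of Whyte, Stark and Woodhouse~\cite{SW} showed that one-ended hyperbolic groups can fail to have this property. Their main examples are the fundamental groups of simple surface amalgams, in which three or more surfaces share a single boundary circle. They went on to make a two-part conjecture~\cite[Conjecture 1.3]{SW} in terms of Bowditch's JSJ decomposition, whose vertex groups are two-ended, maximal hanging Fuchsian, or rigid. In this paper we prove both parts.

\begin{thm}\label{thm:main}
Let $G$ be a one-ended hyperbolic group that is not Fuchsian. If the JSJ decomposition of $G$ has no maximal hanging Fuchsian vertex group, then $G$ is commensurably coHopfian.
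\end{thm}

\begin{thm}\label{thm:flex}
Let $G$ be a one-ended hyperbolic group that is not Fuchsian. If the JSJ decomposition of $G$ has no rigid vertex group, then $G$ is not commensurably coHopfian.
\end{thm}

The group $G$ may have torsion and need not be residually finite. Stark and Woodhouse suggested that Theorem~\ref{thm:main} might require the image of the embedding to be quasiconvex; no such assumption is made here.

Lazarovich~\cite[Theorem A]{Laz} proved that isomorphic finite-index subgroups of a non-elementary hyperbolic group have the same index. Since Fuchsian groups are virtually Poincar\'e duality groups, we obtain the following.

\begin{cor}
Let $G$ be a one-ended hyperbolic group that does not split over a two-ended subgroup. Then every subgroup of $G$ that is isomorphic to a subgroup of finite index $n$ has index $n$. This applies when $\p G$ is a Menger curve or a Sierpi\'nski carpet, and when $G$ is infinite and has property~{\rm (T)}.
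\end{cor}

Our proof of Theorem~\ref{thm:main} is probabilistic. We iterate an embedding $\varphi$, inserting a random conjugation at each step. On the rigid vertex groups, the $n$-th iterate is realized by a map $f_n$ whose average stretch is bounded independently of $n$. For $j<i$, a typical point in the image of $f_i$ lies near the image of $f_j$. This statement can be written as an inner product of bounded vectors in a Hilbert space, and weak compactness then allows us to exchange $i$ and $j$. A volume count shows that the exchanged statement is impossible if $\varphi$ keeps sending rigid vertex groups to infinite-index subgroups. A second use of the exchange shows that $\varphi$ cannot shrink edge groups, as the embeddings in~\cite{SW} do. It then follows that $\varphi$ induces an isomorphism of the JSJ tree.

\subsection*{Earlier work}

Besides Poincar\'e duality groups, the commensurably coHopfian examples in~\cite{SW} are certain amalgams built from closed hyperbolic $3$-manifold groups, which are treated using Mostow rigidity. The proof of Theorem~\ref{thm:flex} extends the covering construction of~\cite[Sections 2 and 3]{SW}.

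The closest precursor to Section~\ref{sec:energy} is a theorem of Lazarovich, Krishna M~S and Mj~\cite[Theorem A]{LKM}. For a residually finite one-ended hyperbolic group with no cut pairs in its boundary, they bound the average distortion of embeddings of finite-index subgroups, after passing to a fixed subgroup of finite index. Proposition~\ref{prop:energy} removes residual finiteness and applies to a rigid vertex group of any JSJ decomposition. As in their work, we pull back a bicombing and bound the resulting cochains in terms of their coboundaries. This strategy originates with Delzant~\cite{Delzant}, and Mineyev's bicombing was brought into it in~\cite{Laz}. Lemma~\ref{lem:branch} is a variant of a lemma of Benjamini--Schramm~\cite{BS}, which Hutchcroft~\cite{Hut} adapted to hyperbolic graphs. The use of bisets to iterate an embedding comes from self-similar groups~\cite{Nek}, and the exchange of $i$ and $j$ is an instance of Grothendieck's double limit criterion~\cite{Gro}.

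\subsection{Summary}

The table records the outcome for one-ended hyperbolic groups that are not Fuchsian. The first three rows settle the three problems left open in the table of~\cite{SW}. We do not classify the groups in the last row.

\begin{center}\small
\begin{tabular}{|l||l|}
\hline
JSJ decomposition & Commensurably coHopfian? \\
\hline
trivial & always (Theorem~\ref{thm:main}) \\
two-ended and rigid vertex groups & always (Theorem~\ref{thm:main}) \\
two-ended and hanging Fuchsian vertex groups & never (Theorem~\ref{thm:flex}) \\
both rigid and hanging Fuchsian vertex groups & sometimes (\cite[Section 4]{SW}) \\
\hline
\end{tabular}
\end{center}

Section~\ref{sec:flex} recalls the JSJ tree and proves Theorem~\ref{thm:flex}. Section~\ref{sec:energy} constructs maps with bounded average stretch, and Section~\ref{sec:iterate} applies them to the iterates of an embedding. Section~\ref{sec:rigid} completes the proof of Theorem~\ref{thm:main}.

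\section{Groups without rigid vertex groups are not commensurably coHopfian}\label{sec:flex}

Throughout, $G$ is a one-ended hyperbolic group that is not Fuchsian, meaning that $\p G$ is not a circle. Let $T$ be its JSJ tree~\cite{Bowditch, Swarup}; see~\cite[Section 3]{CP} for a summary that includes (J3) below. The action of $G$ on $T$ is minimal, cocompact and without inversions. Edge stabilizers are two-ended and vertex stabilizers are quasiconvex. There are three kinds of vertices, and adjacent vertices are of different kinds.
\begin{itemize}
\item[(J1)] A \emph{two-ended} vertex has a two-ended stabilizer and finite valence at least two. Distinct two-ended vertices have non-commensurable stabilizers.
\item[(J2)] The stabilizer of a \emph{hanging} vertex is non-elementary and acts properly and cocompactly on a convex subset of $\mathbb{H}^2$ with non-empty geodesic boundary. The incident edges correspond equivariantly to the boundary lines.
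\item[(J3)] The stabilizer $A$ of a \emph{rigid} vertex is non-elementary. If $F\subset \p G$ has at most two points, then $\Lambda A - F$ lies in one component of $\p G - F$, where $\Lambda A$ is the limit set of $A$.
\end{itemize}

We need the following special case of a lemma of Neumann.

\begin{lemma}\cite[Lemma 3.2]{Neumann}\label{lem:neumann}
Let $\Sigma$ be a compact connected oriented surface of positive genus with non-empty boundary, and let $D$ be odd. Then $\Sigma$ has a degree-$D$ cover in which each boundary component has connected preimage.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:flex}]
The vertex groups are virtually free, so $G$ has a quasiconvex virtual hierarchy. Hence $G$ is virtually compact special~\cite[Theorem 13.3]{Wise}, and its quasiconvex subgroups are separable~\cite{HW}. We may therefore pass to a finite-index normal subgroup with torsion-free vertex stabilizers, in which two-ended vertex stabilizers fix all incident edges and the surfaces given by (J2) are orientable of positive genus. This subgroup is $\pi_1(X)$, where $X$ consists of finitely many circles and oriented surfaces $\Sigma_1,\dots,\Sigma_m$ of positive genus, each boundary component being glued to a circle by a homeomorphism. Each circle has at least two boundary components glued to it. Some circle has at least three, since $X$ is not a closed surface.

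We first build closed surfaces in $X$. Take two copies $\Sigma_i^{\pm}$ of each $\Sigma_i$. If $\beta_1,\dots,\beta_k$ are the boundary components at a circle, glue $\beta_l^+$ to $\beta_{l+1}^-$, with indices mod $k$. The result is a closed surface with a locally injective map to $X$. Let $Z_i$ be an orientable connected cover, of degree one or two, of the component containing $\Sigma_i^+$. It contains a copy of $\Sigma_i$, and we orient it compatibly with this copy. Put
\[
D = 1+\prod_{i=1}^m |\chi(Z_i)|, \qquad n_i = \frac{(D-1)\chi(\Sigma_i)}{\chi(Z_i)}.
\]
Then $D$ is odd and each $n_i$ is a positive integer. The covers $\widehat\Sigma_i\to\Sigma_i$ from Lemma~\ref{lem:neumann} glue together to a connected degree-$D$ cover $\widehat X\to X$.

Next, choose a non-separating simple closed curve $\alpha$ in $\Sigma_i$. Cut $\Sigma_i$ and $n_i$ copies of $Z_i$ along $\alpha$. Reglue these $n_i+1$ surfaces cyclically, joining the left side of $\alpha$ in each to the right side of $\alpha$ in the next. We obtain a connected oriented surface $\Sigma_i'$ with boundary $\p\Sigma_i$ and
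\[
\chi(\Sigma_i') = \chi(\Sigma_i)+n_i\chi(Z_i) = \chi(\widehat\Sigma_i).
\]
Let $X'$ be obtained from $X$ by replacing each $\Sigma_i$ with $\Sigma_i'$. Identify each circle of $\widehat X$ with the circle it covers, by a homeomorphism that respects lifted orientations. The induced maps $\p\widehat\Sigma_i\to\p\Sigma_i'$ preserve orientation, so they extend to homeomorphisms $\widehat\Sigma_i\to\Sigma_i'$. Thus $X'\cong\widehat X$.

Give each $\Sigma_i$ a hyperbolic metric with geodesic boundary components of length one, and make the gluings isometric. Then $X$ is locally CAT$(-1)$, and the natural map $X'\to X$ is a local isometric embedding for the pulled-back metric. It therefore lifts to an isometric embedding of universal covers~\cite[Proposition II.4.14]{BH}. Some $Z_i$ crosses a circle at which at least three boundary components meet, and uses only two of them there. So the image of the universal cover of $X'$ misses a complementary component of a lift of that circle. This component contains points arbitrarily far from the image. Hence $\pi_1(X')\cong\pi_1(\widehat X)$ embeds in $\pi_1(X)$ with infinite index.
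\end{proof}

\section{Equivariant maps of bounded energy}\label{sec:energy}

In this section $A$ is the stabilizer of a rigid vertex and $S_A$ is a finite symmetric generating set of $A$. Fix a word metric $d$ on $G$, and choose $\delta$ so that Gromov products satisfy $(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta$. Products with no subscript are based at $1$. The letter $C$ denotes constants that depend only on these data.

By a \emph{biset} we mean a non-empty set $M$ with commuting free left and right actions of $G$, such that $G\bs M$ is finite. Each right orbit is a copy of $G$ and carries the word metric. The words \emph{invariant} and \emph{equivariant} refer to the left action. For $x\in M$, the subgroup $K_x=\{h\in G : xh\in Gx\}$ has finite index, and the equation
\[
xh=\psi_x(h)\,x
\]
defines an injective homomorphism $\psi_x\colon K_x\to G$. We write $\E$ and $\Prob$ for expectation and probability when $x$ is uniform in $G\bs M$. If $x$ is uniform, then so is $xh$ for each $h\in G$. The \emph{energy} of an equivariant map $f\colon M\to G$ is
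\[
E(f)=\E\sum_{s\in S_A} d\big(f(x),f(xs)\big).
\]
Changing $S_A$ changes the energy by a bounded factor.

We will often use \emph{mass transport}: if $U$ and $V$ are free $G$-sets and $\Phi\ge0$ is an invariant function on $U\times V$, then
\[
\sum_{u\in G\bs U}\ \sum_{v\in V}\Phi(u,v)=\sum_{v\in G\bs V}\ \sum_{u\in U}\Phi(u,v).
\]

Regard a real $1$-chain in the Cayley graph as an odd function on the oriented edges, which $G$ permutes freely.

\begin{thm}[{Mineyev~\cite[Theorem 10]{Mineyev}; see also \cite[Section 3]{Laz}}]\label{thm:mineyev}
There is an equivariant family of $1$-chains $q[x,y]=-q[y,x]$, for $x,y\in G$, such that $\p q[x,y]=y-x$, the support of $q[x,y]$ lies in the $C$-neighborhood of a geodesic from $x$ to $y$, and
\[
\|q[x,y]\|_\infty\le C,\qquad \|q[x,y]+q[y,z]+q[z,x]\|_1\le C .
\]
\end{thm}

In particular, $d(x,y)\le\|q[x,y]\|_1\le C(d(x,y)+1)$.

Let $m$ be a finitely supported measure on $G$, of total mass $\|m\|$. Call $x\in G$ a \emph{$(\tau,\rho)$-branch point} of $m$ if
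\[
m\{y : (y|z_1)_x\le\rho \text{ and } (y|z_2)_x\le\rho\}\ge\tau\qquad\text{for all } z_1,z_2\in G.
\]
We will use the following criterion.
\begin{itemize}
\item[$(*)$] Suppose three sets each have measure at least $\tau$, and $(y|y')_x\le\rho$ whenever $y$ and $y'$ come from different ones. Then $x$ is a $(\tau,\rho+\delta)$-branch point.
\end{itemize}
Indeed, a point $z$ can satisfy $(y|z)_x>\rho+\delta$ for points $y$ from at most one of the sets.

\begin{lemma}\label{lem:branch}
The number of $(\tau,\rho)$-branch points of $m$ is at most $C_\rho\|m\|/\tau$, where $C_\rho$ depends only on $G$ and $\rho$.
\end{lemma}

\begin{proof}
Call $x$ a \emph{center} of a finite set $P\subset G$ if $(1|y)_x$, $(1|y')_x$ and $(y|y')_x$ are at most $\rho$ for some $y,y'\in P$. We first show that the number of centers is $O(|P|)$.

Order $P$ greedily. Choose $p_1$ arbitrarily and put $b_1=0$. Then choose $p_l$ among the remaining points to minimize $b_l=\max_{i<l}(p_l|p_i)$. The sequence $b_l$ is non-decreasing. Let $x$ be a center, witnessed by $y$ and $y'$. If $y=y'$, then $d(x,y)\le\rho$. Otherwise put $n=(y|y')$, so that
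\[
|d(1,x)-n|\le2\rho,\qquad (x|y),\,(x|y')\ge n-3\rho .
\]
Let $l$ be the last index with $b_l\le n+2\delta$. There is $i\le l$ such that $p_i=y$ or $(p_i|y)>n+2\delta$, and there is a similar index $i'\le l$ for $y'$. Hyperbolicity gives $i\ne i'$ and $(p_i|p_{i'})\ge n-2\delta$. Say $i<i'$. Then $|b_{i'}-n|\le2\delta$ and $(x|p_{i'})\ge n-3\rho-\delta$. So $x$ is boundedly close to the point at distance $b_{i'}$ from $1$ on a geodesic to $p_{i'}$. This gives the bound on centers.

Now let $P_1$ and $P_2$ be independent random sets, each containing each point $y$ independently with probability $\min\{1,m(y)/\tau\}$. A set of measure at least $\tau$ meets $P_i$ with probability at least $1/2$. Let $x$ be a branch point. With probability at least $1/4$, there is $y\in P_1$ with $(y|1)_x\le\rho$, and then $y'\in P_2$ with $(y'|1)_x,(y'|y)_x\le\rho$. In this case $x$ is a center of $P_1\cup P_2$. The expected size of $P_1\cup P_2$ is at most $2\|m\|/\tau$, and the lemma follows.
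\end{proof}

The next lemma is where (J3) enters. For an antisymmetric function $\omega$ on $G\times G$ and a constant $D$, let $n(\omega)$ be the number of pairs $(x,s)\in G\times S_A$ with $\omega(x,xs)\neq0$, and put
\[
m_\omega(y)=\sum_{y_1,y_2,y_3\in B(y,D)}|\omega(y_1,y_2)+\omega(y_2,y_3)+\omega(y_3,y_1)| .
\]

\begin{lemma}\label{lem:gauge}
After enlarging $S_A$, one can choose $D$ so that the following holds. Let $\omega$ be antisymmetric, bounded by the constant of Theorem~\ref{thm:mineyev}, and non-zero on only finitely many pairs at distance at most $2D$. For $0<\tau<1$ there is a function $\bar u\colon G\to\R$, supported on at most $Cn(\omega)$ points, such that
\[
\sum_{x\in G}\sum_{s\in S_A}|\omega(x,xs)+\bar u(xs)-\bar u(x)|\le C\tau\, n(\omega)+C\tau^{-2}\|m_\omega\| .
\]
The assignment $\omega\mapsto\bar u$ commutes with left translations and with change of sign.
\end{lemma}

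\begin{proof}
For each $\xi\in\p G$, fix a geodesic ray $\gamma_\xi$ from $1$ to $\xi$. Choose $\xi_1,\dots,\xi_7\in\Lambda A$ in distinct $G$-orbits. Since $A$ is quasiconvex, there are sequences $a_i(n)\in A$ with $a_i(0)=1$ that stay boundedly close to $\gamma_{\xi_i}(n)$. Enlarge $S_A$ to contain the finitely many non-trivial elements $a_i(n)^{-1}a_i(n+1)$ and their inverses. We will take $D$ larger than the lengths of the elements of $S_A$. Define
\[
I_i(x)=\sum_{n\ge0}\omega\big(xa_i(n),xa_i(n+1)\big),\qquad u(x)=\operatorname{median}\big(I_1(x),\dots,I_7(x)\big),
\]
and put $\omega'(x,xs)=\omega(x,xs)+u(xs)-u(x)$.

Fix a visual metric $\varrho(\xi,\xi')\asymp\theta^{(\xi|\xi')}$ on $\p G$, where $0<\theta<1$. It is doubling and linearly connected~\cite[Proposition 4]{BK}. By the theorem of Tukia and Mackay~\cite[Theorem 1.1]{Mackay}, every neighborhood of an arc in $\p G$ contains a \emph{quasi-arc} with the same endpoints. This is an arc in which the diameter of each subarc is at most a constant times the distance between its ends. For a quasi-arc $J$, let $\Cone(J)=\{\gamma_\xi(n):\xi\in J,\ n\ge0\}$.

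\begin{claim}\label{claim:arcs}
There are a constant $\rho$ and a finite set $\mathcal J$ of quasi-arcs with the following property. Let $s\in S_A$, let $z_1,z_2\in G$, and let $F,F'\subset\{1,\dots,7\}$ have four elements each. Then some $J\in\mathcal J$ joins $\xi_i$ to $s\xi_j$ with $i\in F$ and $j\in F'$, and satisfies $(y|z_1),(y|z_2)\le\rho$ for all $y\in\Cone(J)$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $\zeta_1,\zeta_2\in G\cup\p G$. We can choose $i\in F$ and $j\in F'$ with $i\ne j$ so that neither $\xi_i$ nor $s\xi_j$ lies in $\{\zeta_1,\zeta_2\}$. These are distinct points of $\Lambda A$. By (J3) and local connectivity, they are joined by an arc, and hence by a quasi-arc $J$, that avoids $\zeta_1$ and $\zeta_2$. The products $(y|z)$ are bounded for $y\in\Cone(J)$ and $z$ in a neighborhood of $\{\zeta_1,\zeta_2\}$. The claim follows from the compactness of $(G\cup\p G)^2$.
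\end{proof}

\begin{claim}\label{claim:cone}
If $D$ is large enough and $J\in\mathcal J$ joins $\xi_i$ to $s\xi_j$, then
\[
|\omega(1,s)+I_j(s)-I_i(1)|\le C\,m_\omega(\Cone(J)).
\]
\end{claim}

\begin{proof}[Proof of Claim]
Let $J_0=\{\xi_i,s\xi_j\}$ and $\eps_n=\theta^n\varrho(\xi_i,s\xi_j)$. For $n\ge1$, let $J_n\supset J_{n-1}$ be a maximal $\eps_n$-separated subset of $J$. Suppose $\zeta<\zeta'$ are consecutive points of $J_n$ in the order along $J$. The subarc between them is connected, so for $n\ge1$ one of its points is within $\eps_n$ both of a point of $J_n$ that is $\le\zeta$ and of one that is $\ge\zeta'$. Since $J$ is a quasi-arc, this subarc has diameter at most $C\eps_n$; the same is clear for $n=0$. By doubling, it contains at most $C$ points of $J_{n+1}$.

Put $p_n(\zeta)=\gamma_\zeta(n)$, except that $p_n(\xi_i)=a_i(n)$ and $p_n(s\xi_j)=sa_j(n)$. To consecutive points $\zeta<\zeta'$ of $J_n$, associate the loop
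\[
p_n(\zeta),\ p_n(\zeta'),\ p_{n+1}(\zeta'),\ \dots,\ p_{n+1}(\zeta),\ p_n(\zeta),
\]
where the dots run backwards through the intermediate points of $J_{n+1}$. This loop has at most $C$ vertices, all boundedly close to $\gamma_\zeta(n)$. Take $D$ larger than this bound. Triangulating the loop shows that the sum of $\omega$ around it has absolute value at most $Cm_\omega(\gamma_\zeta(n))$.

Add these sums over all $n$ and all consecutive pairs. Only finitely many terms are non-zero, and they telescope to $\omega(1,s)+I_j(s)-I_i(1)$. Finally, a point $y$ can equal $\gamma_\zeta(n)$ only if $n=d(1,y)$, and by doubling only for boundedly many $\zeta\in J_n$.
\end{proof}

Suppose $\omega'(x,xs)\ge\tau$. There are four indices $i$ with $I_i(x)\le u(x)$ and four indices $j$ with $I_j(xs)\ge u(xs)$. For all such pairs, $\omega(x,xs)+I_j(xs)-I_i(x)\ge\tau$. The two claims, translated by $x$, show that $x$ is a $(\tau/C,\rho)$-branch point of $m_\omega$. The case $\omega'(x,xs)\le-\tau$ is symmetric. By Lemma~\ref{lem:branch},
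\begin{equation}\label{eq:weak}
\#\{(x,s):|\omega'(x,xs)|\ge\tau\}\le C\|m_\omega\|/\tau .
\end{equation}

Let $m'$ be the counting measure on the points $y$ with $\omega(y,ys)\ne0$ for some $s\in S_A$, so that $\|m'\|\le n(\omega)$. If $|u(x)|\ge c>0$, then four of the rays $\{xa_i(n)\}_n$ each have $m'$-measure at least $\max\{1,c/C\}$. Points on distinct rays have bounded Gromov products at $x$. By $(*)$ and Lemma~\ref{lem:branch},
\begin{equation}\label{eq:supp}
\#\{x:u(x)\ne0\}\le Cn(\omega),\qquad \#\{x:|u(x)|>1/\tau\}\le C\tau\,n(\omega).
\end{equation}

Let $\bar u$ be the truncation of $u$ to $[-1/\tau,1/\tau]$, and put $\bar\omega(x,xs)=\omega(x,xs)+\bar u(xs)-\bar u(x)$. Always $|\bar\omega|\le C/\tau$, so the pairs counted in \eqref{eq:weak} contribute at most $C\tau^{-2}\|m_\omega\|$ to the sum in the lemma. Consider the remaining pairs. If $|u|\le1/\tau$ at both $x$ and $xs$, then $|\bar\omega|=|\omega'|<\tau$, and $\omega'$ is non-zero on at most $Cn(\omega)$ pairs by \eqref{eq:supp}. Otherwise $\bar\omega(x,xs)$ lies between $\omega(x,xs)$ and $\omega'(x,xs)$, so it is bounded, and there are at most $C\tau n(\omega)$ such pairs. This proves the inequality.
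\end{proof}

\begin{prop}\label{prop:energy}
Every biset $M$ admits an equivariant map $f\colon M\to G$ with $E(f)\le C$.
\end{prop}

\begin{proof}
The energies of equivariant maps lie in $|G\bs M|^{-1}\Z_{\ge0}$, so we may choose $f$ of least energy. For an oriented edge $e$ of the Cayley graph, and $x,x'$ in the same right orbit of $M$, put
\[
\omega_e(x,x')=q[f(x),f(x')](e).
\]
Pairs at distance at most $2D$ form finitely many left orbits, and $G$ acts freely on oriented edges. So $\omega_e$ is non-zero on only finitely many such pairs. Apply Lemma~\ref{lem:gauge} to $\omega_e$ on each right orbit to obtain $\bar u_e\colon M\to\R$. Mass transport and Theorem~\ref{thm:mineyev} give
\[
\sum_e n(\omega_e)\le C|G\bs M|\,(E(f)+1),\qquad \sum_e\|m_{\omega_e}\|\le C|G\bs M|,
\]
where $e$ runs over representatives of the orbits of oriented edges.

Let $U(x)$ be the $1$-chain $e\mapsto\bar u_e(x)$. It depends equivariantly on $x$, and it is finitely supported by mass transport. Put $c(x,s)=q[f(x),f(xs)]+U(xs)-U(x)$. Lemma~\ref{lem:gauge} and mass transport yield
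\begin{equation}\label{eq:chain}
\E\sum_{s\in S_A}\|c(x,s)\|_1\le C\tau(E(f)+1)+C\tau^{-2}.
\end{equation}

We convert this into a competitor for $f$. Let $\nu_x$ be the $0$-chain $f(x)+\p U(x)$, so that $\p c(x,s)=\nu_{xs}-\nu_x$. Define functions on $G$ by
\[
h_x(y)=\sum_{z}\nu_x(z)\,d(z,y),\qquad r_x(y)=\sup_{y'\in G}\big(d(y,y')-h_x(y')\big).
\]
Distance functions are $1$-Lipschitz. Therefore $|r_x-r_{xs}|\le\|c(x,s)\|_1$, and $r_x$ is within $\|U(x)\|_1$ of $d(\cdot,f(x))$. In particular $r_x$ attains its minimum, at a point $f'(x)$ that we may choose equivariantly.

Put $y_0=f'(x)$ and $y_1=f'(xs)$. Then $r_x(y_1)\le r_x(y_0)+2\|c(x,s)\|_1$. If $y$ is a vertex closest to the midpoint of a geodesic from $y_0$ to $y_1$, hyperbolicity gives
\[
d(y,y')\le\max\{d(y_0,y'),d(y_1,y')\}-\tfrac12d(y_0,y_1)+C\qquad\text{for all }y'.
\]
Hence $r_x(y_0)\le r_x(y)\le r_x(y_1)-\frac12d(y_0,y_1)+C$, and so $d(y_0,y_1)\le4\|c(x,s)\|_1+C$. By \eqref{eq:chain},
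\[
E(f)\le E(f')\le C\tau E(f)+C\tau^{-2}.
\]
Choose $\tau$ with $C\tau\le1/2$.
\end{proof}

Maps of bounded energy are nearly unique and nearly injective, in the following sense.

\begin{lemma}\label{lem:unique}
If $f,f'\colon M\to G$ are equivariant, then $\E\,d(f(x),f'(x))\le C(E(f)+E(f')+1)$.
\end{lemma}

\begin{proof}
For each oriented edge $e$, the function $u_e(x)=q[f(x),f'(x)](e)$ on $M$ is finitely supported. Since $A$ is non-amenable,
\[
\sum_{x\in M}|u_e(x)|\le C\sum_{x\in M}\sum_{s\in S_A}|u_e(xs)-u_e(x)| .
\]
Sum over the orbits of edges and apply mass transport. It remains to note that $q[f(xs),f'(xs)]-q[f(x),f'(x)]$ is within $C$, in the $\ell^1$ norm, of $q[f'(x),f'(xs)]-q[f(x),f(xs)]$.
\end{proof}

\begin{lemma}\label{lem:mult}
For all $E_0,R,\eps>0$ there is $L$ with the following property. If $f\colon M\to G$ is equivariant and $E(f)\le E_0$, then the set $P_x=\{x'\in xG: d(f(x),f(x'))\le R\}$ satisfies $\Prob(|P_x|>L)\le\eps$.
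\end{lemma}

\begin{proof}
Fix $n>9/\eps$. Taking high powers of independent elements of infinite order, we find $\rho$ and $g_1,\dots,g_n\in A$ such that $d(1,g_i)>2\rho+3\delta$ and $(g_i|g_j),(g_i^{-1}|g_j^{-1})\le\rho$ for $i\ne j$. By Markov's inequality there is $R'$, independent of $M$ and $f$, such that with probability at least $1-\eps/3$ we have $d(f(x),f(xg_i))\le R'$ for all $i$.

Let $\beta=\Prob(|P_x|>L)$. Call $(x,i)$ \emph{good} if $|P_x|>L$ and at least half of the points $y\in P_x$ satisfy $(y|xg_i^{-1})_x\le\rho+\delta$. Each $y$ violates this inequality for at most one $i$. So if $|P_x|>L$, then $(x,i)$ is good for at least $n-1$ indices. The expected number of $i$ for which $(xg_i,i)$ is good is therefore at least $(n-1)\beta$. Hence there are at least three such $i$ with probability at least $\beta-3/n$.

If $(xg_i,i)$ is good, then at least $L/2$ points $y\in P_{xg_i}$ satisfy
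\[
(y|xg_i)_x=d(1,g_i)-(y|x)_{xg_i}>\rho+2\delta .
\]
Points obtained from different indices have Gromov product at most $\rho+2\delta$ at $x$. Represent each left orbit by its unique point $x$ with $f(x)=1$. By $(*)$, a proportion at least $\beta-2\eps/3$ of the representatives are $(L/2,\rho+3\delta)$-branch points, in their right orbits, of the counting measure on $f^{-1}(B(1,R+R'))$. This set has $|B(1,R+R')|\,|G\bs M|$ elements. By Lemma~\ref{lem:branch}, $\beta-2\eps/3\le 2C_{\rho+3\delta}|B(1,R+R')|/L$, which is at most $\eps/3$ for large $L$.
\end{proof}

\section{Iterating an embedding}\label{sec:iterate}

For the rest of the paper, $T$ has no hanging vertices, $K\le G$ has finite index, and $\varphi\colon K\to G$ is an injective homomorphism.

Let $M_1$ be the quotient of $G\times G$ by the relation $(g\varphi(k),h)\sim(g,kh)$ for $k\in K$. It is a biset, with $G\bs M_1=K\bs G$. Put $M_0=G$, and let $M_n=M_1\times_G\dots\times_GM_1$ have $n$ factors. These are bisets, and $M_{j+n}=M_j\times_GM_n$.

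Let $v_1,\dots,v_p$ represent the orbits of rigid vertices, and let $A_1,\dots,A_p$ be their stabilizers. Fix finite symmetric generating sets of the $A_t$, contained in the generating set of $G$. Put $Y_n=M_n\times\{1,\dots,p\}$. A point $y=(x,t)$ has \emph{type} $t$, and we write $yh=(xh,t)$ for $h\in A_t$. The orbit $yA_t$ is the \emph{sheet} of $y$. We view it as a Cayley graph of $A_t$, and from now on $d$ denotes distance within a sheet. The sheets of $Y_0$ correspond to the rigid vertices of $T$, and they are uniformly quasiconvex cosets in $G$. We have $Y_{j+n}=M_j\times_GY_n$. For $x\in M_j$, the map $y\mapsto[x,y]$ takes sheets of $Y_n$ isomorphically onto sheets of $Y_{j+n}$.

\begin{lemma}\label{lem:elliptic}
The stabilizer of a sheet of $Y_n$ preserves a unique sheet of $Y_0$.
\end{lemma}

\begin{proof}
The stabilizer of the sheet of $(x,t)$ is $\psi_x(K_x\cap A_t)$. Let $K_x$ act on $T$ through $\psi_x$; edge stabilizers are then finite or two-ended. Suppose the finitely generated group $K_x\cap A_t$ fixes no vertex. Then it contains an element $b$ that translates along an axis. Let $H\le K_x$ be the stabilizer of an edge of this axis. Under an equivariant map from a Cayley graph of $K_x$ to $T$, the preimage of the midpoint of this edge lies in a bounded neighborhood of $H$, and it separates $b^k$ from $b^{-k}$ for large $k$. No non-trivial power of $b$ lies in $H$. So $\Lambda H$, which has at most two points, separates the two fixed points of $b$ in $\p K_x=\p G$. This contradicts (J3). Thus the stabilizer of the sheet fixes a vertex of $T$. Since the stabilizer is non-elementary, this vertex is unique and rigid.
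\end{proof}

For $n\ge1$ and each type $t$, apply Proposition~\ref{prop:energy} to $M_n$ and $A_t$. On each sheet of type $t$, follow the resulting map by a closest-point projection to the coset given by Lemma~\ref{lem:elliptic}, making the choices equivariantly. These projections are uniformly coarsely Lipschitz. We obtain equivariant maps $f_n\colon Y_n\to Y_0$ that send sheets into sheets and have uniformly bounded energy. Let $f_0$ be the identity. For $j\le i$, define
\[
w_{ji}\colon Y_i\to Y_j,\qquad w_{ji}[x,y]=[x,f_{i-j}(y)]\quad(x\in M_j,\ y\in Y_{i-j}).
\]
Thus $w_{0i}=f_i$. By the uniqueness in Lemma~\ref{lem:elliptic}, the maps $w_{ki}$ and $w_{kj}w_{ji}$ send each sheet into the same sheet.

Write $\E_t$ and $\Prob_t$ for averages over a uniform point $y\in G\bs Y_i$ of type $t$. For $h\in A_t$, let $|h|$ be its word length in $A_t$ and put $\Delta_n(h)=\E_t\,d(f_n(y),f_n(yh))$. Let $\mult_R(w,y)$ be the number of points $y'$ in the sheet of $y$ with $d(w(y),w(y'))\le R$.

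\begin{lemma}\label{lem:basic}
There is a constant $C_0\ge1$ such that the following hold for all $k\le j\le i$, all $n$ and $t$, and all $h\in A_t$.
\begin{enumerate}
\item[(a)] $\E_t\,d(w_{ji}(y),w_{ji}(yh))=\Delta_{i-j}(h)\le C_0|h|$.
\item[(b)] $\E_t\,d(w_{ki}(y),w_{kj}w_{ji}(y))\le C_0$.
\item[(c)] $\Delta_{j+n}(h)\le C_0(\Delta_n(h)+2)$.
\item[(d)] Given $R$ and $\eps$, there is $L$, independent of $i,j,t$, with $\Prob_t(\mult_R(w_{ji},y)>L)\le\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
A uniform point of type $t$ in $G\bs Y_{j+n}$ has the form $[x,y]$, where $x\in M_j$ and $y\in Y_n$ are chosen independently and uniformly from orbit representatives, with $y$ of type $t$. This reduces (a) and (d) to the case $j=0$, and (b) to the case $k=0$. Now (a) follows from the energy bound and the triangle inequality, and (d) follows from Lemma~\ref{lem:mult}.

Let $w=w_{j,j+n}$ and condition on $y$. Write $f_n(yh)=f_n(y)h'$. The point $w[x,y]=[x,f_n(y)]$ is uniform among points of its type, and $w[x,yh]=w[x,y]h'$. So the conditional mean distance between $f_jw[x,y]$ and $f_jw[x,yh]$ is $\Delta_j(h')\le C|h'|$. Averaging over $y$ gives the bound $C\Delta_n(h)$. In particular $f_jw$ has bounded energy, and Lemma~\ref{lem:unique} gives (b). Combining (b) with the bound $C\Delta_n(h)$ gives (c).
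\end{proof}

Define a Markov chain on types by $P(t,t')=\Prob_t(f_1(y)\text{ has type }t')$. Fix a stationary distribution $\pi$ that is positive on every recurrent type. For each $N$, choose a random \emph{root} $r_N\in Y_N$ by first choosing its type according to $\pi$ and then choosing uniformly among orbit representatives of that type. For $j\le N$, put $r_j=w_{jN}(r_N)$. As in the proof above, $r_j$ is uniform in $G\bs Y_j$ given its type. It lies in the sheet of $w_{j,j+1}(r_{j+1})$, so by downward induction its type has distribution $\pi$. By Lemma~\ref{lem:basic}(b),
\begin{equation}\label{eq:roots}
\E\,d(r_j,w_{ji}(r_i))\le C_0\qquad(j\le i\le N).
\end{equation}
For an invariant set $\cB\subset Y_i$, put $\|\cB\|=|G\bs\cB|/|G\bs M_i|$. Then $\Prob(r_i\in\cB)\le\|\cB\|$ and $\|Y_i\|=p$. For a bounded quantity depending on $j<i<N$, write
\[
\Lim=\lim_j\,\lim_i\,\lim_N,
\]
where each limit is taken along a fixed non-principal ultrafilter.

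The next two lemmas share the following setting. Fix a type $t$ and events $\cA_j$, for $j<N$, on which $r_j$ has type $t$. Assume they all have the same probability $\alpha$. Let $h$ be a random element of $A_t$, independent of $r_N$, with finitely supported distribution $\mu$. On $\cA_j$, put
\[
y_j=f_j(r_jh).
\]
Fix $\eps>0$ and put $\rho=4C_0/\eps$. Let $L$ be given by Lemma~\ref{lem:basic}(d) for $2\rho$ and $\eps/4$. Note that $\rho$ and $L$ do not depend on $\mu$. For $j<i<N$, on $\cA_j$ and outside an event of probability at most $\eps$, we have
\begin{equation}\label{eq:regular}
\begin{gathered}
d(r_j,w_{ji}(r_i))\le\rho,\qquad d(r_j,w_{j,j+1}(r_{j+1}))\le\rho,\\
\mult_{2\rho}(w_{ji},r_i)\le L,\qquad \mult_{2\rho}(f_j,r_jh)\le L .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:exchange}
Let $R=\big(C_0+\limsup_n\E\,\Delta_n(h)\big)/\eps$. Then
\[
\Lim\ \Prob\big(\cA_j\text{, and }d(y_j,f_i(z))\le\rho\text{ for some }z\in B(r_i,R)\big)\ge\alpha-2\eps .
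\]
\end{lemma}

\begin{proof}
Let $V_j$ be the $\rho$-neighborhood of $f_j(B(r_j,R))$ in $Y_0$. We first bound the probability with $i$ and $j$ exchanged. Let $j<i$, and on $\cA_i$ put $z=w_{ji}(r_ih)$. By Lemma~\ref{lem:basic}(b), the probability that $d(y_i,f_j(z))>\rho$ is at most $\eps$. By \eqref{eq:roots} and Lemma~\ref{lem:basic}(a), the probability that $d(r_j,z)>R$ is at most $(C_0+\E\,\Delta_{i-j}(h))/R$. Hence
\[
\Lim\ \Prob(\cA_i\text{ and }y_i\in V_j)\ge\alpha-2\eps .
\]

For each $N$, consider the Hilbert space of square-integrable $\ell^2(Y_0)$-valued functions of $(r_N,h)$. Let $\mathbf u_j$ be the indicator of $\{y_j\}$ on $\cA_j$, and zero off $\cA_j$. Let $\mathbf v_j$ be the indicator of $V_j$. Their norms are bounded independently of $j$ and $N$, and
\[
\langle\mathbf u_j,\mathbf v_i\rangle=\Prob(\cA_j\text{ and }y_j\in V_i)\qquad\text{for all } i,j<N.
\]
Taking the ultraproduct over $N$, we regard $(\mathbf u_j)$ and $(\mathbf v_j)$ as bounded sequences in one Hilbert space. Let $\mathbf u$ and $\mathbf v$ be their weak limits along the ultrafilter. Then
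\[
\lim_j\lim_i\,\langle\mathbf u_j,\mathbf v_i\rangle=\langle\mathbf u,\mathbf v\rangle=\lim_j\lim_i\,\langle\mathbf u_i,\mathbf v_j\rangle\ge\alpha-2\eps. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:count}
Let $j<i<N$ and let $\cB\subset Y_i$ be invariant. Then
\[
\Prob\big(\cA_j\text{, and }d(y_j,f_i(z))\le\rho\text{ for some }z\in\cB\text{ in the sheet of }r_i\big)\le\eps+L^2\eta\,\|\cB\|,
\]
where $\eta=1$. Suppose in addition that $Z$ is a sheet of $Y_1$, and that on $\cA_j$ the sheet of $r_{j+1}$ has the form $[x,Z]$. Then we may take
\[
\eta=\sup_u\ \mu\{h: d(uh^{-1},f_1(Z))\le\rho\},
\]
where $u$ ranges over the sheet containing $f_1(Z)$.
\end{lemma}

\begin{proof}
Let $r,z$ lie in one sheet of $Y_i$, and let $h\in A_t$. Call $(r,h,z)$ \emph{admissible} if $\mult_{2\rho}(w_{ji},r)\le L$ and there is a point $u\in Y_j$ of type $t$ with
\[
d(uh^{-1},w_{ji}(r))\le\rho,\qquad \mult_{2\rho}(f_j,u)\le L,\qquad d(f_j(u),f_i(z))\le\rho .
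\]
Under the additional hypothesis, we also require that the sheet $Z'$ of $w_{j+1,i}(z)$ has the form $[x,Z]$ and that $d(uh^{-1},w_{j,j+1}(Z'))\le\rho$. If the event in the lemma and \eqref{eq:regular} both occur, then $(r_i,h,z)$ is admissible, with $u=r_jh$.

Fix $z$. Every possible $u$ lies in the sheet of $w_{ji}(z)$, so there are at most $L$ of them. For each $u$, the possible $h$ have $\mu$-measure at most $\eta$. For each $u$ and $h$, there are at most $L$ possible $r$. Thus
\[
\sum_r\mu\{h:(r,h,z)\text{ is admissible}\}\le L^2\eta .
\]
By mass transport, the probability that $(r_i,h,z)$ is admissible for some $z\in\cB$ is at most $L^2\eta\|\cB\|$.
\end{proof}

\begin{prop}\label{prop:index}
Let $Z$ be a sheet of $Y_1$ of recurrent type, and let $\bar Z$ be the sheet containing $f_1(Z)$. Then the stabilizer $H$ of $Z$ has finite index in the stabilizer of $\bar Z$.
\end{prop}

\begin{proof}
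Suppose not, and let $t$ be the type of $\bar Z$. Let $\cA_j$ be the event that the sheet of $r_{j+1}$ has the form $[x,Z]$. Its probability $\alpha$ is positive and independent of $j$ and $N$. Take $\eps=\alpha/5$.

The quotient $H\bs\bar Z$ is an infinite connected Schreier graph of $A_t$. Since $H\bs Z$ is finite, the $\rho$-neighborhood of $f_1(Z)$ projects to a finite subset of this graph. The lazy random walk operator on $\ell^2(H\bs\bar Z)$ is a positive semidefinite contraction with no non-zero fixed vector, so its powers converge strongly to zero. Hence the probability that the walk is in our finite set at time $n$ tends to zero, uniformly in the starting point. Let $\mu$ be the distribution of the lazy random walk on $A_t$ at a time so large that $L^2\eta p<\eps$. Lemma~\ref{lem:exchange}, and Lemma~\ref{lem:count} with $\cB=Y_i$, now give $3\eps=\alpha-2\eps\le\eps+L^2\eta p<2\eps$, a contradiction.
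\end{proof}

Proposition~\ref{prop:index} already proves Theorem~\ref{thm:main} when $T$ is a point. In general we must also prevent the edge groups from shrinking. The limit below exists because $\Delta_n$ is subadditive.

\begin{prop}\label{prop:length}
Let $t$ be a recurrent type and let $b\in A_t$ have infinite order. Then
\[
\inf_n\ \lim_{k\to\infty}\Delta_n(b^k)/k>0 .
\]
\end{prop}

\begin{proof}
Suppose not. Let $\cA_j$ be the event that $r_j$ has type $t$, so $\alpha=\pi(t)>0$, and take $\eps=\alpha/10$. We will take $h=b^k$. By Lemma~\ref{lem:basic}(c), the radius $R$ in Lemma~\ref{lem:exchange} satisfies $R/k\to0$ as $k\to\infty$.

Write $w=w_{ji}$. For an edge $e$ of $Y_i$, let $\ell(e)$ be the distance between the images of its endpoints under $w$. We orient edges in both ways, so that $G$ permutes them freely. Choose constants in the following order.
\begin{enumerate}
\item By Lemma~\ref{lem:basic}(b), choose $\rho'$ so that the set $\cB=\{z\in Y_i:d(f_i(z),f_jw(z))>\rho'\}$ satisfies $\|\cB\|\le\eps/L^2$ for all $j<i$.

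\item Choose $D$ so that for every $D'$, a uniform point $u\in Y_j$ of type $t$ satisfies
\[
\Lim\ \Prob_t\big(\exists u': D<d(u,u')\le D'\text{ and }d(f_j(u),f_j(u'))\le\rho+\rho'\big)\le\eps .
\]
If no such $D$ existed, then for each $n$ there would be $n$ disjoint ranges $(D,D']$ and an index $j$ for which all $n$ probabilities exceed $\eps$. With probability at least $\eps/2$, at least $n\eps/2$ of these events would occur. For large $n$ this contradicts Lemma~\ref{lem:basic}(d).

\item Let $\beta>0$ be small in terms of $G$, $b$, $L$ and $\eps$. Choose $Q\ge1$ so that for every $Q'$,
\[
\Lim\ \frac1{|G\bs M_i|}\sum_{Q<\ell(e)\le Q'}\ell(e)\le\beta,
\]
where the sum is over orbits of edges. This is possible because, by Lemma~\ref{lem:basic}(a), the total over disjoint ranges $(Q,Q']$ is bounded.

\item Choose $k$ large in terms of all the previous constants.

\item By Lemma~\ref{lem:basic}(a), choose $Q'$ so that with probability at least $1-\eps$, every edge in $B(r_i,R)$ has $\ell(e)\le Q'$. Put $D'=RQ'+\rho+|b^k|$.
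\end{enumerate}

Start with the event in Lemma~\ref{lem:exchange}. Remove the event in Lemma~\ref{lem:count}, the failure of \eqref{eq:regular}, the event in (2) for $u=r_jb^k$, and the failure of the event in (5). The remaining event $\mathcal G$ satisfies $\Lim\Prob(\mathcal G)\ge\alpha-7\eps=3\eps$. On $\mathcal G$ there is $z\in B(r_i,R)-\cB$ with $d(f_j(r_jb^k),f_i(z))\le\rho$. Thus $d(f_j(r_jb^k),f_jw(z))\le\rho+\rho'$, while $d(r_jb^k,w(z))\le D'$. We conclude that
\[
d(w(r_i),r_j)\le\rho,\qquad d(w(z),r_jb^k)\le D .
\]
So $w$ stretches a path of length at most $R$ along a segment of length comparable to $k$. We show that this uses more energy than (3) allows.

For $y$ in the sheet of $r_j$, let $r_jb^{\pr(y)}$ be a closest point to $y$ on the quasigeodesic $r_j\langle b\rangle$. By hyperbolicity there is $\sigma$, depending only on $A_t$ and $b$, with two properties. First, $|\pr(y)-\pr(y')|\le\sigma(d(y,y')+1)$. Second, a geodesic from $y$ to $y'$ passes within $\sigma$ of $r_jb^l$ whenever $\pr(y)+\sigma\le l\le\pr(y')-\sigma$.

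Call $(e,u)$ a \emph{long pair} if $e$ is an edge of $Y_i$ with $Q<\ell(e)\le Q'$, and $u\in Y_j$ has type $t$ and lies within $\sigma$ of a geodesic joining the images of the endpoints of $e$. Each $e$ lies in at most $C_1\ell(e)$ long pairs, where $C_1$ depends only on $G$ and $b$. Say that a point $r$ in the sheet of $e$ \emph{sees} $(e,u)$ if $\mult_{2\rho}(w,r)\le L$ and $d(w(r),ub^{-l})\le\rho$ for some $0\le l\le k$. Each long pair is seen by at most $(k+1)L$ points.

\begin{claim}
On $\mathcal G$, the point $r_i$ sees at least $k/2$ long pairs.
\end{claim}

\begin{proof}[Proof of Claim]
Apply $\pr\circ w$ to the vertices of a geodesic from $r_i$ to $z$. This gives a sequence of integers with at most $R$ steps, which starts within $\sigma(\rho+1)$ of $0$ and ends within $\sigma(D+1)$ of $k$. From $\{0,\dots,k\}$, discard the integers not crossed by an increasing step, those crossed by a step with $\ell(e)\le Q$, and those within $\sigma$ of a term of the sequence. We discard at most $\sigma(\rho+D+2)+C_2(R+1)$ integers, where $C_2$ depends only on $\sigma$ and $Q$. Since $k$ is large and $R/k$ is small, at least $k/2$ remain. Each remaining $l$ gives a long pair $(e,r_jb^l)$ seen by $r_i$.
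\end{proof}

By mass transport and (3),
\[
3\eps\le\Lim\Prob(\mathcal G)\le\frac{(k+1)L}{k/2}\,C_1\beta\le4LC_1\beta .
\]
This is a contradiction if $\beta<\eps/(4LC_1)$.
\end{proof}

\section{Groups without hanging Fuchsian vertex groups are commensurably coHopfian}\label{sec:rigid}

We keep the notation of Section~\ref{sec:iterate}, and write $G_v$ and $K_v=K\cap G_v$ for stabilizers in $T$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We must show that $\varphi(K)$ has finite index in $G$. Let $x_0\in M_1$ be the class of $(1,1)$. For a rigid vertex $v$, viewed as a sheet of $Y_0$, the sheet $[x_0,v]$ of $Y_1$ has stabilizer $\varphi(K_v)$. By Lemma~\ref{lem:elliptic}, this group fixes a unique rigid vertex $\bphi(v)$. The map $\bphi$ is $\varphi$-equivariant, and $P(t,t')$ is the proportion of $g\in K\bs G$ with $\bphi(gv_t)\in Gv_{t'}$. Call $v$ \emph{recurrent} if its type $t$ is recurrent, and write $\pi(v)=\pi(t)$. If $v$ is recurrent, then so is $\bphi(v)$, and by Proposition~\ref{prop:index},
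\begin{equation}\label{eq:finite}
[G_{\bphi(v)}:\varphi(K_v)]<\infty .
\end{equation}
This finishes the proof if $T$ is a point, so assume that it is not.

Let $v$ be recurrent and let $v'\ne v$ be rigid. Then
\begin{equation}\label{eq:inj}
\bphi(v')\ne\bphi(v).
\end{equation}
Otherwise \eqref{eq:finite} would force $K_v\cap K_{v'}$ to have finite index in $K_{v'}$, although it fixes an edge.

Let $c$ be a two-ended vertex adjacent to a recurrent vertex $v$, and let $v'$ be another neighbor of $c$. A finite-index subgroup of $\varphi(K_c)$ fixes the non-trivial path from $\bphi(v)$ to $\bphi(v')$. By (J1), this path has length two, and its midpoint is the unique two-ended vertex whose stabilizer is commensurable to $\varphi(K_c)$. Call this vertex $\bphi(c)$. Then $\bphi$ maps the neighbors of $c$ to neighbors of $\bphi(c)$, and it is injective on such vertices $c$ by (J1). So $\bphi$ induces an injective $\varphi$-equivariant map from the set $\cE$ of edges with a recurrent endpoint to itself.

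We introduce lengths and volumes. Let $\tl$ denote stable translation length in the Cayley graph of $G$. For a two-ended subgroup $B\le G$, put $\len(B)=\tl(b)/[B:\langle b\rangle]$, where $b\in B$ has infinite order; this does not depend on $b$. In each abstract commensurability class of non-elementary hyperbolic groups, fix a group $B_0$. For $B$ in this class, put $\vol(B)=[B_0:B_0']/[B:B']$, where $B_0'$ and $B'$ are isomorphic subgroups of finite index. This is well defined by Lazarovich's theorem~\cite[Theorem A]{Laz}, quoted in the introduction, and it is an isomorphism invariant. Both $\len$ and $\vol$ are multiplied by $n$ on passing to a subgroup of index $n$.

For $e\in\cE$, let $\kappa(e)=\len(\varphi(K_e))/\len(K_e)$. Equivalently, $\kappa(e)=\tl(\varphi(b))/\tl(b)$ for any $b\in K_e$ of infinite order. Define a non-negative matrix $W$ and a positive row vector $\bm$, indexed by $G\bs\cE$, by
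\[
W(e,e')=\frac1{[G:K]}\sum_{\substack{g\in K\bs G\\ \bphi(ge)\in Ge'}}\kappa(ge),\qquad \bm(e)=\frac{\pi(v)\len(G_e)}{\vol(G_v)},
\]
where $v$ is the rigid endpoint of $e$. Let $\one$ be the column vector of ones.

\begin{claim}\label{claim:lower}
For every $e\in\cE$, we have $\inf_n\,(W^n\one)(e)>0$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $b\in G_e$ have infinite order. For $x\in M_n$, put $\kappa(x,b)=\tl(\psi_x(b^k))/\tl(b^k)$, where $k\ge1$ and $b^k\in K_x$. Its average over $x\in G\bs M_n$ is unchanged if $b$ is replaced by a conjugate or a non-trivial power. If $x=[x',x_0g]$ with $x'\in M_{n-1}$, and $k$ is sufficiently divisible, then $\psi_x(b^k)=\psi_{x'}(b')$, where $b'=\varphi(gb^kg^{-1})$ fixes $\bphi(ge)$. Hence $\kappa(x,b)=\kappa(ge)\kappa(x',b')$. By induction, $\E\,\kappa(x,b)=(W^n\one)(e)$.

We may assume that the rigid endpoint of $e$ is $v_t$. For $b^k\in K_x$ we have $f_n(xb^k,t)=\psi_x(b^k)f_n(x,t)$, and the sheets of $Y_0$ are uniformly quasi-isometrically embedded in $G$. So $\lim_k\Delta_n(b^k)/k$ is at most a constant times $\tl(b)\,\E\,\kappa(x,b)$, with constant independent of $n$. Now apply Proposition~\ref{prop:length}.
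\end{proof}

\begin{claim}\label{claim:upper}
We have $\bm W\le\bm$. If equality holds, then for every recurrent $v$, the map $\bphi$ takes the edges at $v$ onto the edges at $\bphi(v)$.
\end{claim}

\begin{proof}[Proof of Claim]
Fix $e'\in\cE$ with rigid endpoint $v'$. A $K$-orbit $Ke$ arises from $[G_e:K_e]$ cosets $g\in K\bs G$ in the definition of $W$, and $[G_e:K_e]\len(G_e)\kappa(e)=\len(\varphi(K_e))$. Therefore
\[
(\bm W)(e')=\frac1{[G:K]}\sum_v\frac{\pi(v)}{\vol(G_v)}\sum_e\len(\varphi(K_e)).
\]
Here $v$ runs over the $K$-orbits of recurrent vertices with $\bphi(v)\in Gv'$, and $e$ runs over the $K_v$-orbits of edges at $v$ with $\bphi(e)\in Ge'$.

Since $\bphi$ is injective on $\cE$, these edges $e$ give distinct $\varphi(K_v)$-orbits of edges at $\bphi(v)$, with stabilizers $\varphi(K_e)$. The edges of $Ge'$ at $\bphi(v)$ form a single $G_{\bphi(v)}$-orbit. If all of them are in the image, the inner sum equals
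\[
[G_{\bphi(v)}:\varphi(K_v)]\len(G_{e'})=\frac{[G_v:K_v]\vol(G_v)}{\vol(G_{v'})}\len(G_{e'}),
\]
and otherwise it is strictly smaller. Finally, $\sum_v\pi(v)[G_v:K_v]=[G:K]\,\pi(v')$, because $\pi$ is stationary. The claim follows.
\end{proof}

For $e\in\cE$, let $\nu(e)\ge1$ be the number of recurrent neighbors of its two-ended endpoint. By \eqref{eq:inj}, $\nu(\bphi(e))\ge\nu(e)$. So the vector $\bm'(e)=\nu(e)\bm(e)$ satisfies
\begin{equation}\label{eq:sub}
(\bm'W)(e')\le\nu(e')\,(\bm W)(e')\le\bm'(e').
\end{equation}
The sum $\sum_{n\ge0}(\bm'-\bm'W)W^n\one$ has non-negative terms, and it telescopes to at most $\bm'\one$. By Claim~\ref{claim:lower}, this forces $\bm'W=\bm'$. Both inequalities in \eqref{eq:sub} are therefore equalities. The second shows, by Claim~\ref{claim:upper}, that $\bphi$ is bijective on the edges at each recurrent vertex. The first shows that $\nu(\bphi(e))=\nu(e)$ for every $e\in\cE$. That is, $\bphi$ maps the recurrent neighbors of $c$ bijectively onto those of $\bphi(c)$, whenever $c$ has a recurrent neighbor.

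Consider the non-recurrent rigid vertices at distance two from a recurrent vertex. They form a $G$-invariant set, and by the previous sentence and \eqref{eq:inj}, $\bphi$ maps this set into itself. Their types thus form a closed set of states of a finite Markov chain that contains no recurrent state, so the set is empty. Since $T$ is connected, every rigid vertex is recurrent.

Hence $\bphi\colon T\to T$ is a simplicial map that is bijective on every link, and so it is an isomorphism. It follows that $\varphi(K)$ has finitely many orbits of rigid vertices. By \eqref{eq:finite}, it also meets the stabilizer of each rigid vertex in a subgroup of finite index. Therefore $\varphi(K)$ has finite index in $G$.
\end{proof}

\end{document}
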